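\documentclass[10pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Localization up to the renormalized band edge]{Localization up to the renormalized band edge for the Anderson--Bernoulli model on $\Z^d$ ($d\geq3$)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $H_\omega=-\Delta+\lambda\omega_x\delta_{x,y}$ on $\Z^d$, $d\ge3$, for small $\lambda$ and arbitrary bounded, centered, nonconstant i.i.d. variables $\omega_x$, including Bernoulli variables. We show that the disorder moves the free band edge to a nonrandom energy $E_*(\lambda)$. Above $E_*$ the integrated density of states is close to a translate of the free one. On all of $(-\infty,E_*]$ the spectrum is almost surely pure point with exponentially decaying eigenfunctions. For $d\geq5$ the two regimes are separated by a window of width $\exp(-c\lambda^{-d/2})$, so localization reaches the renormalized edge to all orders in $\lambda$. The width is $\exp(-c/\lambda)$ for $d=4$ and $C\lambda^4\log^2(1/\lambda)$ for $d=3$. The proof replaces order-by-order renormalization by convexity and Talagrand's inequality, and uses a multi-scale analysis that needs no regularity of the distribution.
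\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Anderson model \cite{And58} in dimension $d\geq3$ is expected to have, at weak disorder, localized states near the ends of the spectrum and extended states in between. Localization near the ends is classical for regular distributions \cite{FS83,vDK89,AM93}. For uniform potentials, a recent preprint \cite{OAI26} reports absolutely continuous spectrum on an interval that does not depend on the coupling; see also \cite{YY26}. Where the transition takes place is an open question.

There is a precise prediction. A centered potential of strength $\lambda$ pushes the bottom of the spectrum down by an amount of order $\lambda$, but the states created there live in rare wells. The band itself moves only by the self-energy, which has order $\lambda^2$. The mobility edge should be close to this \emph{renormalized band edge}. For $d\geq5$ weak disorder is irrelevant at the band edge, and the two energies should differ only through rare-region effects, which are invisible at every order in $\lambda$ (cf. \cite{SGR15}).

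The localized side of this prediction has been approached in several steps. For regular distributions, work of Aizenman \cite{Aiz94}, Wang \cite{Wan01} and Klopp \cite{Klo02} gives localization up to $-\lambda^{1+\nu}$ for a small $\nu>0$. Following Spencer \cite{Spe93}, Elgart \cite{Elg09} came within $\lambda^{4-\nu}$ of the second-order self-energy in $d=3$, for every $\nu>0$. Much less is known for Bernoulli potentials. After the continuum work of Bourgain and Kenig \cite{BK05}, localization on the lattice was proved in a neighborhood of the bottom of the spectrum by Ding and Smart \cite{DS20} for $d=2$, by Li and Zhang \cite{LZ22} for $d=3$, and by Li, Liu and Zhang \cite{LLZ26} for general $d$.

The renormalized edge is also the energy at which Bourgain \cite{Bou03} constructed extended states for the decaying Bernoulli potential $\kappa|x|^{-\alpha}\omega_x$, with $d\geq5$ and $\alpha>\frac13$. He subtracted the self-energy through fourth order. Liu, Shi and Zhang \cite{LSZ25} reached $\alpha>\frac14$ by going to sixth order, and described the obstacles that arise at higher orders.

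In this paper we treat the homogeneous model, that is, $\alpha=0$. We construct the renormalized edge without any expansion, and prove localization all the way up to it, for every bounded distribution.

\subsection{Main results}
We use the following notation.
\begin{itemize}
\item $|x|=\max_i|x_i|$, $Q_r(x)=\{y\in\Z^d:|y-x|\le r\}$ and $Q_r=Q_r(0)$.
\item $-\Delta\psi(x)=2d\psi(x)-\sum_{y\sim x}\psi(y)$, and $\sigma=(-\Delta)^{-1}(0,0)$ for $d\geq3$.
\item The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $d$.
\end{itemize}
Our model is
\begin{equation}\label{model}
H=H_\omega=-\Delta+\lambda\omega_x\delta_{x,y},\qquad |\omega_x|\leq1,\quad \E\omega_x=0,\quad \E\omega_x^2=v>0,
\end{equation}
with i.i.d. $\omega_x$. Let $N(E)=\E\langle\delta_0,\one_{(-\infty,E]}(H)\delta_0\rangle$ be its integrated density of states, and let $N_0$ be that of $-\Delta$. Recall that $N_0(r)\asymp r^{d/2}$ for $0<r\le1$. The accuracy of our results is measured by
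\begin{equation}\label{eps}
\eps=\eps(\lambda)=\begin{cases}
\exp(-c\lambda^{-d/2}),&d\geq5,\\
\exp(-c/\lambda),&d=4,\\
C\lambda^4\log^2(1/\lambda),&d=3.
\end{cases}
\end{equation}

The first theorem identifies the edge.

\begin{thm}\label{edgethm}
Let $d\geq3$ and $0<\eta\leq\frac1{100}$. There are constants $c,C>0$ in \eqref{eps}, depending only on $d$ and $\eta$, such that for all sufficiently small $\lambda>0$ there is a nonrandom $E_*=E_*(\lambda)$ with the following properties.
\begin{itemize}
\item[(1)] $|E_*+\sigma v\lambda^2|\lesssim\eta\lambda^2$.
\item[(2)] $N(E_*)\lesssim\eps^d$, and
\[|N(E_*+r)-N_0(r)|\lesssim\eta N_0(r)\quad\text{for all }\eps\leq r\leq1.\]
\item[(3)] With probability at least $1-\eps^d$, there is a function $u$ with
\[\|u-1\|_\infty\leq\eta,\qquad |(H-E_*)u(x)|\leq\eps\quad\text{for }|x|\leq\tfrac13\eps^{-d},\]
and $\langle\delta_0,\one_{(-\infty,E_*+r]}(H)\delta_0\rangle\lesssim r^{d/2}$ for all $\eps\leq r\leq1$.
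\end{itemize}
\end{thm}

Our main result is that everything below this edge is localized.

\begin{thm}\label{locthm}
In the setting of Theorem \ref{edgethm}, the spectrum of $H_\omega$ in $(-\infty,E_*]$ is almost surely pure point. Moreover, every eigenfunction $\psi$ with eigenvalue $E\leq E_*$ satisfies
\[\limsup_{|x|\to\infty}\frac{\log|\psi(x)|}{|x|}\leq-c'\sqrt{E_*-E+\eps},\qquad c'=c'(d,\eta)>0.\]
\end{thm}

\begin{rmk}
\begin{itemize}
\item Property (2) determines $E_*$ up to an error $O(\eps)$. For $d\geq4$, Theorem \ref{locthm} therefore reaches the onset of the band up to an error smaller than every power of $\lambda$. To our knowledge this is new also for smooth distributions. For Bernoulli potentials, the known localized region grows from a neighborhood of the bottom $-\lambda$ to the whole interval $[-\lambda,E_*]$.
\item The function $u$ in (3) is what remains of Bourgain's extended state when $\alpha=0$. By (3), outside an event of probability $\eps^d$, all normalized eigenfunctions with eigenvalue at most $E_*+\eps$ satisfy $|\psi(0)|^2\lesssim\eps^{d/2}$. This probability is negligible compared with $N(E_*+\eps)\asymp\eps^{d/2}$. In this sense the states at the end of our interval are already spread over $\eps^{-d/2}$ sites.
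\item For $d\geq5$ the power $\lambda^{-d/2}$ is optimal in Theorem \ref{edgethm}. Indeed, fix $a_0>0$ with $\P(\omega_0\leq-a_0)>0$. A cube of side $C_0\lambda^{-1/2}$ on which $\omega_x\le-a_0$ has a Dirichlet eigenvalue below $-a_0\lambda/2<E_*$ if $C_0$ is large. Hence $N(E_*)\geq\exp(-C_0'\lambda^{-d/2})$.
\item We do not prove delocalization above $E_*$. Thus the theorem gives the predicted lower bound on the mobility edge, but not the upper bound. For $d=3,4$ we expect the optimal windows to be $C\lambda^4$ and $\exp(-c\lambda^{-2})$, which we do not reach.
\end{itemize}
\end{rmk}

To handle singular distributions we prove a finite-size criterion. Let $H=-\Delta+V$. A \emph{solution in $Q_r(x)$} at energy $E$ is a real function $\psi$ on $Q_r(x)$ with $(H-E)\psi=0$ on $Q_{r-1}(x)$. We call the site $x$ \emph{$(\ell,\gamma,E)$-good} if
\begin{equation}\label{good}
|\psi(x)|\leq e^{-\gamma\ell}\max_{Q_\ell(x)}|\psi|\quad\text{for every solution $\psi$ in }Q_\ell(x),
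\end{equation}
and \emph{bad} otherwise. Throughout,
\[B=2d+6,\qquad A=4dB.\]

\begin{thm}\label{msathm}
Let $V_x\in[-1,1]$ be i.i.d., and let $a,p>0$ satisfy
\begin{equation}\label{nondeg}
\P(|V_0-w|\geq a)\geq p\quad\text{for every }w\in\R.
\end{equation}
There is $\ell_*=\ell_*(d,p)$ with the following property. Let $I\subset[-1,4d+1]$ be a compact interval. Suppose that for some integer $\ell\geq\max\{\ell_*,\log(1/a)\}$ and some $\gamma\in[4/\ell,1]$,
\begin{equation}\label{initial}
\P\big(0\text{ is }(\ell,\gamma,E)\text{-bad}\big)\leq\ell^{-A}\quad\text{for every }E\in I.
\end{equation}
Then almost surely the spectrum of $-\Delta+V$ in $I$ is pure point, and the corresponding eigenfunctions satisfy $\limsup_{|x|\to\infty}|x|^{-1}\log|\psi(x)|\leq-\gamma/15$.
\end{thm}

\subsection{Ideas of the proof}
We work on a large torus with
\[U=(H-E)^{-1}\one,\]
the landscape function of \cite{FM12}. If $U$ is nearly constant, say $U\approx1/s$, then $H-E$ is conjugate to a uniformly elliptic operator with mass $s$. The problem is to find an energy at which this holds with $s\approx\eps$. The expansions in \cite{Spe93,Bou03,Elg09,LSZ25} address the corresponding problem by cancelling diagrams. We raise $E$ in small steps instead, and restore the flatness of $U$ after each step.

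The argument has three ingredients.
\begin{itemize}
\item \emph{Convexity.} The entries of $(H-E)^{-1}$ are convex in $\omega$. When $U$ is flat, they are also stable under changes of $\omega$ of Euclidean size $c\lambda^{-d/4}$, for $d\geq5$. By Talagrand's inequality each $U_x$ is then close to its median, except with probability $\exp(-c\lambda^{-d/2})$. Concentration for convex functionals that are controlled only on a good set is familiar from directed polymers \cite{CH02}.
\item \emph{Symmetry.} By translation invariance, all the $U_x$ have the same median. This common value defines the new mass, so no counterterm has to be computed. Ellipticity gives concentration, and concentration gives back ellipticity with the original constants.
\item \emph{Removal of resonances.} For Theorem \ref{msathm} we reveal the potential shell by shell and count the solutions that decay outward. The revealed potential singles out $O(\ell^d)$ sites further out. If the count does not drop, one of these sites is pivotal. Since the number of candidates does not grow with the radius, the count reaches zero after polynomially many shells.
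\end{itemize}
Removing resonant modes one at a time goes back to \cite{BK05}. The only unique continuation we use is the elementary cone property of Lemma \ref{cone}, which Imbrie \cite{Imb21} used to move eigenvalues for potentials taking many values. Adaptive revealing of the potential also appears in \cite{LLZ26}, where it is used to prove a unique continuation principle. The passage from fixed energies to an interval follows \cite{vDK89,Chu14}.

\subsection{Structure of the paper}
Section \ref{presec} collects the tools. In Section \ref{rensec} we construct $E_*$, and in Section \ref{edgesec} we prove Theorem \ref{edgethm}. Section \ref{msasec}, which is independent of these two sections, proves Theorem \ref{msathm}. Theorem \ref{locthm} follows in Section \ref{locsec}. Two elementary lemmas are proved in Appendix \ref{app}.

\section{Preliminaries}\label{presec}

We use Talagrand's inequality in the following form.

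\begin{lem}[\cite{Tal95}]\label{tal}
Let $\omega\in[-1,1]^n$ have independent coordinates, and let $\cC\subset[-1,1]^n$ be convex and measurable. Then, with the Euclidean distance,
\[\P(\omega\in\cC)\,\P(\operatorname{dist}(\omega,\cC)\geq t)\leq e^{-t^2/16}\quad\text{for all }t>0.\]
\end{lem}

The next lemma concerns deterministic operators on the torus $\T=(\Z/L\Z)^d$, $L\geq3$.

\begin{lem}\label{heat}
Let $H=-\Delta+V$ on $\T$, and let $E\in\R$.
\begin{itemize}
\item[(1)] The set $\{V:H>E\}$ is convex. On it, the entries of $(H-E)^{-1}$ are nonnegative convex functions of $V$.
\item[(2)] Suppose that $L^{-2}\leq s\leq1$, $\frac12\leq u\leq\frac32$ and $(H-E)u=s\one$. Then for real $g$,
\begin{equation}\label{gs}
\langle ug,(H-E)ug\rangle=\sum_{\{x,y\}:\,x\sim y}u_xu_y(g_x-g_y)^2+s\sum_xu_xg_x^2.
\end{equation}
In particular $H-E\geq\frac23s$. The kernel $p_\tau=e^{-\tau(H-E)}$ is nonnegative, and
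\begin{equation}\label{hk}
\sum_yp_\tau(x,y)\leq3,\qquad p_\tau(x,x)\lesssim\tau^{-d/2}e^{-s\tau/3}.
\end{equation}
\end{itemize}
\end{lem}

The last lemma concerns $\Z^d$. Put $C_1=4d+2$.

\begin{lem}\label{cone}
Let $H=-\Delta+V$ with $|V|\leq1$, and let $E\in[-1,4d+1]$.
\begin{itemize}
\item[(1)] If $\psi$ is a solution in $Q_r$ and $|x|\leq r-2$, there is $x'$ with
\[|x'|-|x|\in\{1,2\},\qquad|x'-x|\leq2,\qquad|\psi(x)|\leq C_1|\psi(x')|.\]
\item[(2)] The map $\psi\mapsto(H-E)\psi$ from $\R^{Q_\ell(x)}$ to $\R^{Q_{\ell-1}(x)}$ is onto. If $x$ is $(\ell,\gamma,E)$-good, then every $\psi\in\R^{Q_\ell(x)}$ satisfies
\[|\psi(x)|\leq e^{-\gamma\ell}\max_{Q_\ell(x)}|\psi|+2C_1^{2\ell}\max_{Q_{\ell-1}(x)}|(H-E)\psi|.\]
\end{itemize}
\end{lem}

Lemmas \ref{heat} and \ref{cone} are proved in Appendix \ref{app}.

\section{The renormalization}\label{rensec}

\subsection{Parameters}
Fix $d\geq3$ and $0<\eta\leq\frac1{100}$, and let $\lambda$ be small. Set
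\[\kappa=\eta/20,\qquad s_0=\eta\eps,\qquad L=\lceil\eps^{-d}\rceil.\]
In this section $H=H(\omega)$ is the operator \eqref{model} on $\T=(\Z/L\Z)^d$, and $\omega$ ranges over $[-1,1]^\T$. Define
\begin{equation}\label{t}
t=\begin{cases}
c_1\lambda^{-d/4},&d\geq5,\\
c_1\lambda^{-1}(\log(2/s_0))^{-1/2},&d=4,\\
c_1\lambda^{-1}s_0^{1/4},&d=3.
\end{cases}
\end{equation}
The constant $c_1=c_1(d,\eta)$ is fixed in Lemma \ref{kato}. After that, take $c$ small and $C$ large in \eqref{eps}. In each of the three cases this makes $t^2/\log(1/\eps)$ as large as we wish for small $\lambda$. We may therefore assume
\begin{equation}\label{prob}
\varpi:=10L^de^{-t^2/16}\leq\eps^{2A}\leq\tfrac14.
\end{equation}

When $H(\omega)>E$, write
\[G=(H-E)^{-1},\qquad U=G\one,\qquad\Gamma=\sup\big\{\|G|h|\|_\infty:\ \|h\|_\infty\leq2\lambda,\ \|h\|_2\leq\lambda t\big\}.\]
By Lemma \ref{heat}(1), $U_x$ and $\Gamma$ are convex functions of $\omega$. Flatness of $U$ is expressed by the translation invariant events
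\[\cA_E(s,\rho)=\{\omega:\ H>E,\ \|sU-\one\|_\infty\leq\rho\}.\]

\subsection{Stability}

\begin{lem}\label{kato}
If $c_1$ is small enough and $s_0\leq s\leq1$, then $\Gamma\leq\kappa$ on $\cA_E(s,\frac12)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{heat}(2) to $u=sU$, and split $G=\int_0^\infty p_\tau\,d\tau$ at $T=\kappa/(12\lambda)\geq1$. By \eqref{hk}, the times $\tau\leq T$ contribute at most $3T\cdot2\lambda=\kappa/2$ to $(G|h|)(x)$. The remaining times contribute at most $\lambda tY$, where
\[Y^2=\Big\|\int_T^\infty p_\tau\delta_x\,d\tau\Big\|_2^2=\int_{2T}^\infty(\tau-2T)p_\tau(x,x)\,d\tau\lesssim\int_T^\infty\tau^{1-d/2}e^{-s\tau/3}\,d\tau.\]
The last integral is $O(T^{2-d/2})$ for $d\geq5$, $O(\log(2/s_0))$ for $d=4$, and $O(s_0^{-1/2})$ for $d=3$. By \eqref{t}, we have $\lambda tY\leq\kappa/2$ if $c_1$ is small in terms of $d$ and $\kappa$.
\end{proof}

\begin{lem}\label{pert}
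Suppose that $H(\omega')>E$, $\Gamma(\omega')\leq\frac12$ and $\|\omega-\omega'\|_2\leq t$. Then $H(\omega)>E$, and
\[\Gamma(\omega)\leq2\Gamma(\omega'),\qquad\|U(\omega)-U(\omega')\|_\infty\leq2\Gamma(\omega')\|U(\omega')\|_\infty.\]
\end{lem}

\begin{proof}
Put $h=\lambda(\omega-\omega')$ and $G'=G(\omega')$. Regarding $h$ as a multiplication operator, we have $\|G'h\|_{\ell^\infty\to\ell^\infty}\leq\Gamma(\omega')\leq\frac12$. Thus $H(\omega')+\tau h-E$ is invertible for all $\tau\in[0,1]$, and so it stays positive. Both estimates follow from $G(\omega)=\sum_{k\geq0}(-G'h)^kG'$.
\end{proof}

\subsection{Self-improvement of flatness}

\begin{lem}\label{improve}
Let $s_0\leq s\leq1$, and suppose that $\P(\cA_E(s,\frac12))\geq\frac12$. Then there is a nonrandom $s'>0$ with $\P(\cA_E(s',\eta))\geq1-\varpi$.
\end{lem}

\begin{proof}
Write $q=e^{-t^2/16}$, and consider the convex sets
\[\cC_0=\{H>E,\ \Gamma\leq\kappa,\ s\|U\|_\infty\leq\tfrac32\},\qquad\cC_1=\{H>E,\ \Gamma\leq2\kappa,\ s\|U\|_\infty\leq2\}.\]
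Lemma \ref{kato} gives $\P(\cC_0)\geq\frac12$. By Lemma \ref{pert}, every point at distance less than $t$ from $\cC_0$ lies in $\cC_1$. Hence $\P(\cC_1)\geq1-2q$ by Lemma \ref{tal}.

Let $m$ be a median of $U_0$ conditioned on $\cC_0$. By translation invariance, for every $x\in\T$,
\[\P(\cC_0\cap\{U_x\leq m\})\geq\tfrac14,\qquad\P(\cC_0\cap\{U_x\geq m\})\geq\tfrac14.\]
The set $\cC_0\cap\{U_x\leq m\}$ is convex. By Lemma \ref{pert}, points at distance less than $t$ from it satisfy $U_x\leq m+8\kappa/s$. Therefore
\[\P(\cC_1\cap\{U_x>m+8\kappa/s\})\leq4q.\]
The set $\cC_1\cap\{U_x<m-8\kappa/s\}$ is also convex. Points at distance less than $t$ from it satisfy $U_x<m$, so it has distance at least $t$ from $\cC_0\cap\{U_x\geq m\}$. Lemma \ref{tal} shows that its probability is at most $4q$.

A union bound now gives $H>E$ and $\|U-m\one\|_\infty\leq8\kappa/s$ with probability at least $1-\varpi$. This event meets $\cA_E(s,\frac12)$, so $sm\geq\frac12-8\kappa$. With $s'=1/m$ we obtain on this event
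\[\|s'U-\one\|_\infty\leq\frac{8\kappa}{sm}\leq20\kappa=\eta.\qedhere\]
\end{proof}

\begin{prop}\label{ren}
There are nonrandom $E_*\in\R$ and $s\in[s_0/2,s_0]$ such that the event $\cA=\cA_{E_*}(s,\eta)$ has probability at least $1-\varpi$.
\end{prop}

\begin{proof}
For $E=-1$, the maximum principle gives $(1+\lambda)^{-1}\leq U\leq(1-\lambda)^{-1}$. Thus $\cA_{-1}(1,\eta)$ has probability one.

Suppose that $\P(\cA_E(s,\eta))\geq1-\varpi$ with $s_0\leq s\leq1$, and put $E'=E+s/10$. On $\cA_E(s,\eta)$, positivity of the entries of $G$ gives
\[\Big(\frac{1-\eta}s\Big)^k\leq G^k\one\leq\Big(\frac{1+\eta}s\Big)^k.\]
Consequently $H>E'$, and $U'=(H-E')^{-1}\one=\sum_{k\geq0}(s/10)^kG^{k+1}\one$ satisfies
\begin{equation}\label{step}
1.09\leq sU'\leq1.13.
\end{equation}
In particular $\cA_E(s,\eta)\subset\cA_{E'}(s,\frac12)$. Lemma \ref{improve} provides $s'$ with $\P(\cA_{E'}(s',\eta))\geq1-\varpi$. This event meets $\cA_E(s,\eta)$, so \eqref{step} implies $0.87\leq s'/s\leq0.93$.

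Repeat the step until the mass first falls below $s_0$. The errors do not accumulate, because each application of Lemma \ref{improve} returns the same $\eta$ and $\varpi$.
\end{proof}

\section{The band edge: Proof of Theorem \ref{edgethm}}\label{edgesec}

Let $E_*$, $s$ and $\cA$ be as in Proposition \ref{ren}. We identify $\T$ with a cube centered at the origin, up to rounding, and use the same potential on this cube and on $\T$. Write $H_\T$ for the operator on the torus. On $\cA$ the function $u=sU$ satisfies
\begin{equation}\label{u}
(H_\T-E_*)u=s\one,\qquad\|u-1\|_\infty\leq\eta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{edgethm}]
(1) Sum \eqref{u} over $\T$ and use translation invariance. This gives
\begin{equation}\label{sum}
\lambda\E[\omega_0u_0\one_\cA]-E_*\E[u_0\one_\cA]=s\P(\cA).
\end{equation}
Let a prime indicate that $\omega_0$ has been resampled. Since $\E\omega_0=0$,
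\[\E[\omega_0u_0\one_\cA]=\tfrac12\E\big[(\omega_0-\omega_0')(u_0-u_0')\one_{\cA\cap\cA'}\big]+O(\varpi).\]
On $\cA\cap\cA'$, the resolvent identity gives $u_0-u_0'=-\lambda(\omega_0-\omega_0')G(0,0)u_0'$. Next use the variational formula $G(0,0)=\sup_f\{2f_0-\langle f,(H_\T-E_*)f\rangle\}$ together with \eqref{gs}:
\[G(0,0)=(1+O(\eta))(-\Delta_\T+s)^{-1}(0,0)=(1+O(\eta))\sigma.\]
The last equality holds for small $\lambda$, because $s\to0$ and $L\sqrt s\geq\eps^{-1}$. Hence
\[\E[\omega_0u_0\one_\cA]=-(1+O(\eta))\sigma v\lambda+O(\varpi).\]
Insert this in \eqref{sum}. Since $s+\varpi=o(\lambda^2)$, assertion (1) follows.

(2) Tile $\Z^d$ by cubes of side $L$. Passing to periodic boundary conditions is a perturbation of rank $O(L^{d-1})$ per cube, so
\begin{equation}\label{ids}
N(E)=L^{-d}\,\E\operatorname{Tr}\one_{(-\infty,E]}(H_\T)+O(L^{-1}).
\end{equation}
The same holds for $N_0$. On $\cA$ we have $H_\T>E_*$, and thus $N(E_*)\lesssim\varpi+L^{-1}\lesssim\eps^d$.

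Let $e_j$ be the ordered eigenvalues of $-\Delta_\T$. By \eqref{gs} and the min-max principle, on $\cA$ the $j$th eigenvalue of $H_\T-E_*$ lies between
\[\Big(\frac{1-\eta}{1+\eta}\Big)^2e_j\quad\text{and}\quad\Big(\frac{1+\eta}{1-\eta}\Big)^2e_j+2s.\]
For $r\geq\eps$ we have $s\leq\eta r$. Thus \eqref{ids} gives
\[N_0((1-8\eta)r)-O(\eps^d)\leq N(E_*+r)\leq N_0((1+8\eta)r)+O(\eps^d).\]
This proves (2), since $N_0'(r)\lesssim r^{d/2-1}$ for $0<r\leq2$ and $\eps^d\leq\eta\eps^{d/2}$.

(3) Work on $\cA$. The periodic extension of $u$ has the required properties. For the spectral measure, put $\tau=1/r\leq1/\eps$. Then
\[\langle\delta_0,\one_{(-\infty,E_*+r]}(H)\delta_0\rangle\leq e\cdot e^{-\tau(H-E_*)}(0,0).\]
Apply the Feynman--Kac formula for the random walk with jump rate $2d$. Paths with at most $L/3$ jumps stay in the cube identified with $\T$, so they contribute at most $e^{-\tau(H_\T-E_*)}(0,0)\lesssim r^{d/2}$, by \eqref{hk}. Since $|\lambda\omega_x-E_*|\leq1$, the other paths contribute at most
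\[e^\tau\,\P\big(\mathrm{Poisson}(2d\tau)>L/3\big)\leq e^{(4d+1)\tau-L/3}\leq\eps^d.\qedhere\]
\end{proof}

\section{Multi-scale analysis: Proof of Theorem \ref{msathm}}\label{msasec}

In this section $H=-\Delta+V$ satisfies the assumptions of Theorem \ref{msathm}. Until \S\ref{allE} we fix an energy $E\in I$, an integer $\ell\geq\max\{\ell_*,\log(1/a)\}$ and a rate $\gamma\in[2/\ell,1]$. ``Good'' means $(\ell,\gamma,E)$-good, and
\[\theta=e^{-\gamma\ell}\leq e^{-2}<\tfrac15.\]
The events below are semialgebraic in finitely many of the $V_x$, and hence measurable.

\subsection{Counting decaying solutions}
For $j\geq0$, define
\[S_j=\{y:j\ell\leq|y|<(j+1)\ell\},\qquad D_j=S_0\cup\dots\cup S_{j+1}=Q_{(j+2)\ell-1},\qquad M_j(\psi)=\max_{S_j}|\psi|.\]
Let $\cF_j$ be the $\sigma$-algebra generated by the potential in $Q_{(j+2)\ell-2}$. It determines the solutions in $D_j$. Call the shell $S_j$ good if all its sites are good; this event lies in $\cF_j$. If $j\geq1$ and $S_j$ is good, then \eqref{good} and $\theta<1$ give
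\begin{equation}\label{three}
M_j(\psi)\leq\theta\max\{M_{j-1}(\psi),M_{j+1}(\psi)\}\quad\text{for every solution $\psi$ in }D_j.
\end{equation}

Call a linear space of solutions in $D_j$ \emph{$j$-decaying} if each of its nonzero elements satisfies
\[M_j(\psi)>0\quad\text{and}\quad M_{j+1}(\psi)\leq M_j(\psi).\]
Let $k_j$ be the largest dimension of such a space. It is $\cF_j$-measurable.

\begin{lem}\label{count}
\begin{itemize}
\item[(1)] Let $j\geq1$ and let $S_j$ be good. Then all elements of a $j$-decaying space satisfy $M_j\leq\theta M_{j-1}$. Restriction to $D_{j-1}$ maps this space injectively onto a $(j-1)$-decaying space. In particular $k_j\leq k_{j-1}$.
\item[(2)] $k_j$ is at most the number of bad sites in $S_0\cup\dots\cup S_j$.
\end{itemize}
\end{lem}

\begin{proof}
For a nonzero element, $M_j\leq\theta M_{j+1}$ is impossible. So (1) follows from \eqref{three}.

If (2) fails, some nonzero element of a $j$-decaying space vanishes at all these bad sites. Then \eqref{good} gives $\max_{i\leq j}M_i\leq\theta\max_{i\leq j+1}M_i$. Since $M_{j+1}\leq M_j$, this forces $M_j=0$, a contradiction.
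\end{proof}

The next lemma replaces the Wegner estimate. Put $n=5d\ell$ and
\[\cE_j=\{S_{j+1},\dots,S_{j+n}\text{ are good, and }k_{j+n}=k_j\geq1\}\in\cF_{j+n}.\]

\begin{lem}\label{drop}
For $0\leq j\leq\ell^B$,
\[\P(\cE_j\mid\cF_j)\leq1-\frac p{2(9\ell)^d}.\]
\end{lem}

\begin{proof}
Fix the potential in $Q_{(j+2)\ell-2}$, and thereby $k=k_j$. Write $\cE$ for the set of completions that belong to $\cE_j$, and assume that $\cE$ is nonempty. For $V\in\cE$, choose a $(j+n)$-decaying space $\cK(V)$ of dimension $k$. By Lemma \ref{count}(1), $M_j$ is a norm on $\cK(V)$, and
\begin{equation}\label{decay}
M_{j+1}(\psi)\leq\theta M_j(\psi),\qquad M_{j+n}(\psi)\leq\theta^nM_j(\psi)\qquad(\psi\in\cK(V)).
\end{equation}
Fix once and for all one completion $V^0\in\cE$, a function $\psi_0\in\cK(V^0)$ with $M_j(\psi_0)=1$, and a site $b\in S_j$ with $|\psi_0(b)|=1$. Let
\[X=\{x\in S_{j+2}:|x-b|\leq4\ell\},\qquad\beta=\tfrac12C_1^{-2\ell}.\]
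The potential on $X$ has not been revealed, and $|X|\leq(9\ell)^d$.

\smallskip
\emph{Step 1. For every $V\in\cE$ there are $\psi\in\cK(V)$ and $x\in X$ with $M_j(\psi)\leq\frac32$ and $|\psi(x)|\geq\beta$.}

We claim that $M_j(\psi-\psi_0)\leq\frac12$ for some $\psi\in\cK(V)$. Suppose not. Then every $\phi=z\psi_0+\psi$, with $z\in\R$ and $\psi\in\cK(V)$, satisfies $|z|\leq2M_j(\phi)$, and hence $M_j(\psi)\leq3M_j(\phi)$. By \eqref{decay},
\[M_{j+1}(\phi)\leq\theta(|z|+M_j(\psi))\leq5\theta M_j(\phi)\leq M_j(\phi).\]
The restrictions of these functions to $D_j$ are solutions for the revealed potential. They form a $j$-decaying space of dimension $k+1$, which is impossible.

The claim gives $M_j(\psi)\leq\frac32$ and $|\psi(b)|\geq\frac12$. At most $2\ell$ applications of Lemma \ref{cone}(1), starting from $b$, lead to the required $x$.

\smallskip
\emph{Step 2. Let $V,\psi,x$ be as in Step 1. If $V'$ differs from $V$ only at $x$, and $|V_x'-V_x|\geq a$, then $V'\notin\cE$.}

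Suppose that $V'\in\cE$. For $\psi'\in\cK(V')$, apply Green's identity to $\psi$ and $\psi'$ on $Q_{(j+n)\ell}$. The boundary terms involve only $S_{j+n}$, so \eqref{decay} gives
\[|V_x-V_x'|\,|\psi(x)|\,|\psi'(x)|\lesssim((j+n)\ell)^{d-1}\theta^{2n}M_j(\psi').\]
Here $a\geq e^{-\ell}$, $\theta^n\leq e^{-10d\ell}$ and $C_1\leq e^{2d}$. For large $\ell$ we obtain
\begin{equation}\label{small}
|\psi'(x)|\leq\theta^nM_j(\psi')\quad\text{for all }\psi'\in\cK(V').
\end{equation}

Now let $\phi=z\psi+\psi'$, with $Z:=|z|+M_j(\psi')>0$. For the operator with potential $V$, the function $(H-E)\phi$ is supported at $x$ and has size at most $2\theta^nZ$, by \eqref{small}. Also $M_{j+n}(\phi)\leq2\theta^nZ$. Put $M^*=\max_{j<i<j+n}M_i(\phi)$. Since the shells are good for $V$, Lemma \ref{cone}(2) yields
\[M^*\leq\theta\max\{M_j(\phi),M^*,2\theta^nZ\}+4C_1^{2\ell}\theta^nZ.\]
For large $\ell$ this implies
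\begin{equation}\label{Mstar}
M^*\leq\tfrac12M_j(\phi)+\tfrac1{100}\beta Z.
\end{equation}

We next show that $M_j(\phi)\geq\beta Z/6$. If $M_j(\psi')\geq2|z|$, then
\[M_j(\phi)\geq M_j(\psi')-\tfrac32|z|\geq Z/6.\]
Otherwise $|z|>Z/3$. In that case \eqref{small} gives
\[M^*\geq|\phi(x)|\geq\beta Z/3-\theta^nZ\geq\beta Z/4,\]
and the lower bound follows from \eqref{Mstar}.

Returning to \eqref{Mstar}, we find $M_{j+1}(\phi)\leq M^*\leq M_j(\phi)$ and $M_j(\phi)>0$. The potentials $V$ and $V'$ agree on $D_j$. So the restrictions of the functions $\phi$ to $D_j$ form a $j$-decaying space of dimension $k+1$. This contradiction proves Step 2.

\smallskip
\emph{Step 3. The probability estimate.}

For $x\in X$, let $\cE^x$ be the set of $V\in\cE$ for which every change of $V_x$ by at least $a$ leads out of $\cE$. By Steps 1 and 2, $\cE=\bigcup_{x\in X}\cE^x$. Resampling $V_x$ preserves the conditional law, so \eqref{nondeg} gives $\P(\cE^c)\geq p\,\P(\cE^x)$. Therefore
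\[1=\P(\cE^c)+\P(\cE)\leq(1+|X|/p)\,\P(\cE^c),\]
which proves the lemma.
\end{proof}

\subsection{The induction step}

\begin{prop}\label{induct}
Suppose that $\P(0\text{ is }(\ell,\gamma,E)\text{-bad})\leq\ell^{-A}$, and put $\ell'=\ell^B$. Then
\[\P\big(0\text{ is }(\ell',\gamma-\ell^{-2},E)\text{-bad}\big)\leq(\ell')^{-A}.\]
\end{prop}

\begin{proof}
Goodness of sites at mutual distances greater than $2\ell$ depends on disjoint sets of variables. The probability that $Q_{\ell'}$ contains $2B$ such sites which are all bad is at most
\[\big((2\ell'+1)^d\ell^{-A}\big)^{2B}\leq\tfrac12(\ell')^{-A}.\]
Exclude this event. The bad sites in $Q_{\ell'}$ are then covered by $2B$ cubes of radius $2\ell$. They meet at most $12B$ shells, and their number is at most $k_*=2B(4\ell+1)^d$. Put $J=\ell'/\ell$. By Lemma \ref{count}(2), $k_j\leq k_*$ for all $j<J$.

Let $w=n\ell^{2d+1}$. For $0\leq j<J$, consider the event
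\[\cB_j=\{k_j\leq k_*,\ S_{j+1},\dots,S_{j+w}\text{ are good},\ k_{j+w}\geq1\}.\]
On $\cB_j$ the sequence $k_j,\dots,k_{j+w}$ is nonincreasing. Hence at most $k_*$ of the $\ell^{2d+1}$ events $\cE_j,\cE_{j+n},\dots,\cE_{j+w-n}$ fail. By Lemma \ref{drop}, each of them fails with conditional probability at least $q=p/(2(9\ell)^d)$, given the preceding ones. The exponential Markov inequality gives
\[\P(\cB_j)\leq\exp\big(k_*-\tfrac12q\ell^{2d+1}\big)\leq e^{-\ell}\]
for $\ell\geq\ell_*(d,p)$. Exclude all these events as well. This costs probability at most $Je^{-\ell}\leq\frac12(\ell')^{-A}$.

Let $\psi$ be a solution in $Q_{\ell'}$, and let $0\leq j\leq J-3$. Lemma \ref{cone}(1) always gives
\begin{equation}\label{crude}
M_j(\psi)\leq C_1^\ell M_{j+1}(\psi).
\end{equation}
Call $j$ regular if $j>w$ and $S_{j-w},\dots,S_j$ are good. For such $j$ we have $k_{j-1}=0$, because $\cB_{j-w-1}$ does not occur. Thus $M_{j-1}(\psi)\leq M_j(\psi)$, since otherwise $\psi$ would span a $(j-1)$-decaying space. Now \eqref{three} gives
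\begin{equation}\label{fine}
M_j(\psi)\leq\theta M_{j+1}(\psi).
\end{equation}
At most $(12B+1)(w+1)=O(\ell^{2d+2})$ indices are not regular. Use \eqref{crude} for these and \eqref{fine} for the others. Since $\gamma\leq1$, we obtain
\[|\psi(0)|\leq M_0(\psi)\leq\exp\big(-\gamma\ell'+O(\ell^{2d+3})\big)\max_{Q_{\ell'}}|\psi|.\]
As $\ell'=\ell^{2d+6}$, the loss in the rate is at most $\ell^{-2}$.
\end{proof}

\subsection{From fixed energies to the interval}\label{allE}

\begin{proof}[Proof of Theorem \ref{msathm}]
Let $\ell_0=\ell$ and $\ell_{i+1}=\ell_i^B$. Since $\sum_i\ell_i^{-2}\leq2\ell^{-2}\leq\gamma/2$, Proposition \ref{induct} can be iterated. It gives
\begin{equation}\label{allscales}
\P\big(x\text{ is }(\ell_i,\gamma/2,E)\text{-bad}\big)\leq\ell_i^{-A}\quad\text{for all }i\geq0,\ x\in\Z^d,\ E\in I.
\end{equation}

Let $F_{i,x}(E)$ be the supremum of $\psi(x)^2/\|\psi\|_2^2$ over nonzero solutions in $Q_{\ell_i}(x)$. Let $T_E$ be the surjective map of Lemma \ref{cone}(2) for this cube. Then $F_{i,x}(E)$ is the $(x,x)$ entry of the projection $1-T_E^*(T_ET_E^*)^{-1}T_E$. It is therefore a rational function of $E$, of degree $O(\ell_i^d)$ and without real poles. Consequently
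\[I_{i,x}=\{E\in I:F_{i,x}(E)\geq e^{-\gamma\ell_i/2}\}\]
is a union of $O(\ell_i^d)$ closed intervals, some of which may be points. By \eqref{allscales}, $\P(E\in I_{i,x})\leq\ell_i^{-A}$ for each fixed $E\in I$.

If two such sets intersect, the left endpoint of a component of one of them lies in the other. For $|x-y|>2\ell_i$ the sets are independent, so
\[\P(I_{i,x}\cap I_{i,y}\neq\emptyset)\lesssim\ell_i^{d-A}.\]
Since $A>2dB+d$, the Borel--Cantelli lemma shows that almost surely, for all large $i$,
\begin{equation}\label{disjoint}
I_{i,x}\cap I_{i,y}=\emptyset\quad\text{whenever }x,y\in Q_{10\ell_{i+1}}\text{ and }|x-y|>2\ell_i.
\end{equation}

Fix such a potential. Let $\psi$ be a real, polynomially bounded solution on $\Z^d$ at an energy $E\in I$, with $\psi(x_0)\neq0$. Then $E\in I_{i,x_0}$ for all large $i$. Otherwise $|\psi(x_0)|\leq e^{-\gamma\ell_i/4}\ell_i^{C_\psi}$ along a subsequence, which is impossible. By \eqref{disjoint}, for large $i$,
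\[|\psi(y)|\leq e^{-\gamma\ell_i/5}\max_{Q_{\ell_i}(y)}|\psi|\quad\text{if }3\ell_i\leq|y-x_0|\leq9\ell_{i+1}.\]
If $R=|y-x_0|\in[6\ell_i,6\ell_{i+1})$, we can iterate this inequality $\lfloor R/(2\ell_i)\rfloor\geq R/(3\ell_i)$ times. It follows that $|\psi(y)|\leq R^{C_\psi}e^{-\gamma R/15}$ for large $R$.

For spectrally almost every $E$ there is a nonzero polynomially bounded solution (Shnol's theorem, see \cite{Kir08}). We have shown that for $E\in I$ every such solution is an exponentially decaying eigenfunction. The theorem follows.
\end{proof}

\section{Localization: Proof of Theorem \ref{locthm}}\label{locsec}

\begin{proof}[Proof of Theorem \ref{locthm}]
Since $\omega_0$ is centered and nonconstant, there are $a_0,p>0$ with $\P(\omega_0\geq a_0)\geq p$ and $\P(\omega_0\leq-a_0)\geq p$. Thus $V=\lambda\omega$ satisfies \eqref{nondeg} with $a=\lambda a_0$. Take $\ell=\lceil1/\eps\rceil$. For small $\lambda$ we have $\ell\geq\max\{\ell_*,\log(1/a)\}$, and $Q_\ell$ lies in the cube identified with $\T$.

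Fix $r\in[0,\frac12]$, and put
\[I=[-1,E_*-r],\qquad m=r+s/2,\qquad\nu=\sqrt{m/(4d)},\]
where $s$ comes from Proposition \ref{ren}. Let $H_Q$ be the restriction of $H$ to $\ell^2(Q_{\ell-1})$. On the event $\cA$, Lemma \ref{heat}(2) gives $H_Q-E\geq m$ for all $E\in I$.

We apply the Combes--Thomas argument. With $W(x)=\nu|x|$, every real $f$ satisfies
\[\langle f,e^W(H_Q-E)e^{-W}f\rangle\geq\big(m-2d(\cosh\nu-1)\big)\|f\|_2^2\geq\tfrac m2\|f\|_2^2.\]
Hence $|(H_Q-E)^{-1}(0,y)|\leq2m^{-1}e^{-\nu|y|}$. Expressing a solution in $Q_\ell$ through its boundary values, we get
\[|\psi(0)|\lesssim\ell^dm^{-1}e^{-\nu(\ell-1)}\max_{Q_\ell}|\psi|.\]
Since $m\geq\eta\eps/4$, we have $\nu\ell\gtrsim\sqrt{\eta/\eps}$, which is much larger than $\log(1/\eps)$. So on $\cA$ the origin is $(\ell,\nu/2,E)$-good, and $\nu/2\in[4/\ell,1]$. By \eqref{prob}, $\P(\cA^c)\leq\eps^{2A}\leq\ell^{-A}$. This verifies \eqref{initial}.

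Theorem \ref{msathm} now gives localization in $I$, with decay rate at least $\nu/30\gtrsim\sqrt{r+\eta\eps}$. The spectrum lies in $[-\lambda,\infty)$, so $r=0$ proves the first assertion. Applying the same conclusion to all rational $r\in[0,\frac12]$ gives the stated rate.
\end{proof}

\appendix
\section{Proofs of technical lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{heat}]
(1) The set is convex because $H$ is affine in $V$. On it, $H-E$ is positive definite with nonpositive off-diagonal entries. By the Perron--Frobenius theorem, the random walk expansion
\[(H-E)^{-1}(x,y)=\sum_{k\geq0}\ \sum_{x=x_0\sim\dots\sim x_k=y}\ \prod_{i=0}^k(2d+V_{x_i}-E)^{-1}\]
converges. Each term is positive and log-convex in $V$, and hence convex.

(2) To obtain \eqref{gs}, substitute $(2d+V_x-E)u_x=s+\sum_{y\sim x}u_y$ into the quadratic form. The entries of $p_\tau$ are nonnegative, and $\partial_\tau p_\tau u=-sp_\tau\one\leq0$. So $p_\tau u\leq u$, which gives the first bound in \eqref{hk}.

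For the second bound we follow Nash \cite{Nas58}. Splitting the Fourier series at frequency $\rho$ gives
\[\|g\|_2^2\lesssim\rho^d\|g\|_1^2+\rho^{-2}\big(\|\nabla g\|_2^2+L^{-2}\|g\|_2^2\big)\quad\text{for every }\rho>0.\]
For $\rho<1/L$ this is trivial. Optimizing in $\rho$, we get
\[\|g\|_2^{2+4/d}\lesssim\big(\|\nabla g\|_2^2+L^{-2}\|g\|_2^2\big)\|g\|_1^{4/d}.\]
Apply this to $g=(p_\tau\delta_x)/u$, which has $\|g\|_1\leq6$. By \eqref{gs} and $s\geq L^{-2}$, the function $y(\tau)=\|p_\tau\delta_x\|_2^2$ satisfies $-y'\gtrsim y^{1+2/d}$. Therefore $y(\tau)\lesssim\tau^{-d/2}$. Finally, $H-E\geq\frac23s$ implies
\[p_\tau(x,x)=y(\tau/2)\leq e^{-s\tau/3}y(\tau/4).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
Note that $|2d+V_y-E|\leq2d+2$ for every $y$.

(1) Choose a signed coordinate vector $\mathbf e$ with $x\cdot\mathbf e=|x|$. The equation at $x+\mathbf e$ expresses $\psi(x)$ through the values at $x+\mathbf e$, $x+2\mathbf e$ and $x+\mathbf e+\mathbf e'$, where $\mathbf e'$ runs over the signed coordinate vectors orthogonal to $\mathbf e$. The absolute values of the coefficients sum to at most $4d+1$. Each of these sites $x'$ satisfies $|x'|-|x|\in\{1,2\}$ and $|x'-x|\leq2$.

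(2) Let $f\in\R^{Q_{\ell-1}(x)}$. Set $\varphi=0$ on the first two layers of $Q_\ell(x)$ in the first coordinate direction, and on the lateral faces. Solve $(H-E)\varphi=f$ layer by layer. This defines $\varphi$ on $Q_\ell(x)$, with $\max|\varphi|\leq C_1^{2\ell}\max|f|$, and proves surjectivity. For the inequality, take $f=(H-E)\psi$ and apply \eqref{good} to the solution $\psi-\varphi$.
\end{proof}

\begin{thebibliography}{WWWW}
\bibitem[Aiz94]{Aiz94} M. Aizenman, \emph{Localization at weak disorder: some elementary bounds}, Rev. Math. Phys. 6 (1994), 1163--1182.
\bibitem[AM93]{AM93} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.
\bibitem[And58]{And58} P. W. Anderson, \emph{Absence of diffusion in certain random lattices}, Phys. Rev. 109 (1958), 1492--1505.
\bibitem[Bou03]{Bou03} J. Bourgain, \emph{Random lattice Schr\"odinger operators with decaying potential: some higher dimensional phenomena}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1807, Springer, 2003, 70--98.
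\bibitem[BK05]{BK05} J. Bourgain and C. Kenig, \emph{On localization in the continuous Anderson--Bernoulli model in higher dimension}, Invent. Math. 161 (2005), 389--426.
\bibitem[CH02]{CH02} P. Carmona and Y. Hu, \emph{On the partition function of a directed polymer in a Gaussian random environment}, Probab. Theory Related Fields 124 (2002), 431--457.
\bibitem[Chu14]{Chu14} V. Chulaevsky, \emph{From fixed-energy localization analysis to dynamical localization: an elementary path}, J. Stat. Phys. 154 (2014), 1391--1429.
\bibitem[DS20]{DS20} J. Ding and C. Smart, \emph{Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice}, Invent. Math. 219 (2020), 467--506.
\bibitem[vDK89]{vDK89} H. von Dreifus and A. Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. 124 (1989), 285--299.
\bibitem[Elg09]{Elg09} A. Elgart, \emph{Lifshitz tails and localization in the three-dimensional Anderson model}, Duke Math. J. 146 (2009), 331--360.
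\bibitem[FM12]{FM12} M. Filoche and S. Mayboroda, \emph{Universal mechanism for Anderson and weak localization}, Proc. Natl. Acad. Sci. USA 109 (2012), 14761--14766.
\bibitem[FS83]{FS83} J. Fr\"ohlich and T. Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. 88 (1983), 151--184.
\bibitem[Imb21]{Imb21} J. Z. Imbrie, \emph{Localization and eigenvalue statistics for the lattice Schr\"odinger operator with discrete disorder}, Rev. Math. Phys. 33 (2021).
\bibitem[Kir08]{Kir08} W. Kirsch, \emph{An invitation to random Schr\"odinger operators}, Panoramas et Synth\`eses 25, Soc. Math. France, 2008, 1--119.
\bibitem[Klo02]{Klo02} F. Klopp, \emph{Weak disorder localization and Lifshitz tails}, Comm. Math. Phys. 232 (2002), 125--155.
\bibitem[LLZ26]{LLZ26} L. Li, S. Liu and L. Zhang, \emph{Localization near the edge for the lattice Anderson--Bernoulli model on general dimension}, arXiv:2609.30209.
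\bibitem[LZ22]{LZ22} L. Li and L. Zhang, \emph{Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle}, Duke Math. J. 171 (2022), 327--415.
\bibitem[LSZ25]{LSZ25} S. Liu, Y. Shi and Z. Zhang, \emph{Extended states for the random Schr\"odinger operator on $\Z^d$ ($d\geq5$) with decaying Bernoulli potential}, arXiv:2505.04077.
\bibitem[Nas58]{Nas58} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.
\bibitem[OAI26]{OAI26} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, 2026, github.com/openai/math.
\bibitem[Spe93]{Spe93} T. Spencer, \emph{Lifshitz tails and localization}, preprint, 1993.
\bibitem[SGR15]{SGR15} S. V. Syzranov, V. Gurarie and L. Radzihovsky, \emph{Unconventional localization transition in high dimensions}, Phys. Rev. B 91 (2015), 035133.
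\bibitem[Tal95]{Tal95} M. Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. IH\'ES 81 (1995), 73--205.
\bibitem[Wan01]{Wan01} W.-M. Wang, \emph{Localization and universality of Poisson statistics for the multidimensional Anderson model at weak disorder}, Invent. Math. 146 (2001), 365--398.
\bibitem[YY26]{YY26} F. Yang and J. Yin, \emph{Delocalization and bulk universality for finite-volume Anderson models at weak disorder}, arXiv:2612.36895.
\end{thebibliography}

\end{document}
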